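\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Prob}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\renewcommand{\P}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title{Entropy function and Toda flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all limit points of a bounded Jacobi matrix under a flow of the Toda hierarchy are reflectionless on its absolutely continuous spectrum of multiplicity two. This extends a theorem of C.~Remling from shifts to time evolution. The proof rests on an entropy estimate at distance $1/t$ from the spectrum. Our second result is soliton resolution, in the uniform norm, for all finite energy solutions of the Toda lattice. We also treat bounded solutions of the KdV and defocusing NLS equations.
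\end{abstract}

\maketitle

\section{Introduction}
Let $J$ be a bounded Jacobi matrix on $\ell^2(\Z)$,
$$
(J\psi)_n=a_n\psi_{n+1}+b_n\psi_n+a_{n-1}\psi_{n-1},\qquad a_n>0,\quad b_n\in\R.
$$
For a real polynomial $p$ with $p(0)=0$, let $P$ be the strictly upper triangular part of $p(J)$ minus its strictly lower triangular part. The Lax equation $\dot J=[P,J]$ has a unique global solution in the class of bounded Jacobi matrices, and this solution stays unitarily equivalent to the initial matrix \cite[Chapter 12]{Tes}. These equations form the Toda hierarchy. The choice $p(z)=z$ gives the Toda lattice,
\begin{equation}\label{toda}
\dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2).
\end{equation}
We write $p\cdot J$ for the solution at time one, so that $(tp)\cdot J$ is the solution at time $t$. Put $\|p\|=\max_{|z|\le1}|p(z)|$, and let $S^kJ$ be the matrix with coefficients $a_{n+k}$, $b_{n+k}$. Convergence of Jacobi matrices is always entrywise.

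\medskip

For $z$ in the upper half-plane $\C_+$, let $\psi^\pm$ be the Weyl solutions of $J\psi=z\psi$, that is, nonzero solutions square summable at $\pm\infty$. The Weyl functions $m_\pm=\mp\psi_1^\pm/(a_0\psi_0^\pm)$ map $\C_+$ to itself and have boundary values almost everywhere. The set
$$
\Sigma(J)=\{x\in\R:\ \Im m_+(x)>0,\ \Im m_-(x)>0\}
$$
is an essential support of the absolutely continuous spectrum of multiplicity two. The matrix $J$ is called reflectionless on a set if $m_+=-\ov{m_-}$ almost everywhere on it. Solitons and periodic or finite gap waves are reflectionless on their continuous spectrum. Our main result says that every bounded solution acquires this property at large times.

\begin{Thm}\label{t1}
Let $J$ be a bounded Jacobi matrix with $|\Sigma(J)|>0$. Let $n_j\in\Z$, and let $p_j$ be real polynomials of bounded degree with $p_j(0)=0$ and $\|p_j\|+|n_j|\to\infty$. If $S^{n_j}(p_j\cdot J)\to J_\infty$, then the off-diagonal coefficients of $J_\infty$ are bounded away from zero, and $J_\infty$ is reflectionless on $\Sigma(J)$.
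\end{Thm}

In particular, this covers all $\omega$-limit points of any one flow of the hierarchy, in any moving frame. No decay, periodicity or ergodicity is assumed. It follows, for instance, that a solution which is recurrent in time is itself reflectionless on $\Sigma(J)$.

\medskip

The case $p_j=0$ is a theorem of C.~Remling \cite{Rem11}, which builds on work of S.~Breimesser and D.~Pearson \cite{BP}. (His half-line statement follows by reflecting the half-line.) Remling turned to the Toda and KdV hierarchies in \cite{Rem15}. He proved that the modulus of the reflection coefficient can only decrease in the limit, so that $\Sigma(J_\infty)\supset\Sigma(J)$, and he examined whether a general argument could give reflectionless limits. To our knowledge, this question has remained open for the flows, even for \eqref{toda}. Reflectionless limits have been found by asymptotic analysis for special data, such as short range perturbations of constant \cite{Kam,KrT}, periodic \cite{KaT} and step-like \cite{VDO,EMT} backgrounds. The argument for shifts does not carry over directly, since it uses monotonicity of transfer matrices in the spectral parameter, which fails for time evolution.

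\medskip

Both restrictions in Theorem \ref{t1} are needed. If $a_n\equiv1$, $b_n=0$ for $n>0$ and $b_n=5$ for $n\le0$, then the multiplicity one spectrum $[-2,2]$ disappears as $n_j\to-\infty$. If $C_k$ are the Chebyshev polynomials and $p_j(z)=j^{-2}C_{2j+1}(z/\|J\|)$, then $\|p_j\|\to\infty$, but $\|P\|=O(1/j)$ and $p_j\cdot J\to J$.

\medskip

The main idea comes from R.~Bessonov's proof \cite{Bes} of the M\'at\'e--Nevai--Totik theorem. He works at distance $1/n$ from a Lebesgue point of a measure, where its entropy function is small. A sum rule of Bessonov and S.~Denisov \cite{BD} then controls the Schur iterates, and through them the orthogonal polynomials. We replace the Schur algorithm by the flow. At distance $1/t$ from a typical point the initial Weyl functions look constant, and a sum rule bounds the entropy of the evolved ones. This forces the reflection coefficient to decay exponentially away from the real line. A further argument, based on Jensen's inequality, shows that the rate of decay is rarely close to zero. Rescaled transfer matrices at points where the Weyl function has a boundary value were studied, in the monotone case, by B.~Eichinger, M.~Luki\'c and B.~Simanek \cite{ELS}.

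\medskip

Our second result concerns the soliton resolution conjecture. For $\lambda\in\R$ with $|\lambda|=2\cosh\kappa$, $\kappa>0$, define
$$
s_\lambda(y)=\left(\sqrt{1+\frac{\sinh^2\kappa}{\cosh^2\kappa y}}-1,\ \frac{\sgn\lambda\,\sinh^2\kappa}{\cosh\kappa y\,\cosh\kappa(y-1)}\right),\qquad v_\lambda=-\frac{2\sgn\lambda\,\sinh\kappa}{\kappa}.
$$
The soliton with eigenvalue $\lambda$ is the solution $(a_n-1,b_n)=s_\lambda(n-v_\lambda t)$ of \eqref{toda}. The conserved energy $\sum_n(b_n^2/2+a_n^2-1-\log a_n^2)$ is finite exactly when $a-1,b\in\ell^2$. One expects every finite energy solution to split into solitons and a dispersing remainder. For rapidly decaying data this is known, with precise asymptotics, see H.~Kr\"uger and G.~Teschl \cite{KrT}. In the energy space, T.~Mizumachi \cite{Miz} proved asymptotic stability of a soliton under small perturbations. General finite energy data lie outside classical scattering theory: they may have infinitely many eigenvalues and embedded singular spectrum \cite{KS}. For recent results on other integrable equations see \cite{GGM} (Benjamin--Ono) and \cite{Chen} (defocusing NLS with $L^2$ data).

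\begin{Thm}\label{t2}
Let $J$ be a Jacobi matrix such that $\sigma_{\rm ess}(J)=[-2,2]$ and $\Sigma(J)=[-2,2]$ up to a null set. Let $\lambda_1,\lambda_2,\dots$ be its eigenvalues outside $[-2,2]$ (the list may be finite or empty), and let $u(t)=(a_n(t)-1,b_n(t))_{n\in\Z}$ be given by \eqref{toda}. Then there are functions $x_k$ with $x_k(t)/t\to v_{\lambda_k}$ such that
\begin{equation}\label{res}
\lim_{K\to\infty}\ \limsup_{t\to+\infty}\Bigl\|u(t)-\sum_{k\le K}s_{\lambda_k}(\,\cdot-x_k(t))\Bigr\|_{\ell^\infty}=0.
\end{equation}
Every finite energy solution satisfies these assumptions, and for such solutions \eqref{res} holds also in $\ell^q$ for every $q>2$.
\end{Thm}

Other backgrounds, and the KdV and NLS equations, are treated at the end of Section \ref{s3}. Our proofs use compactness and give no rates. They also leave the following questions open.

\begin{Prob}
Find the asymptotics in $\ell^2$ of the remainder in \eqref{res} for finite energy solutions.
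\end{Prob}

\begin{Prob}
Determine which part of the absolutely continuous spectrum of multiplicity one survives in $J_\infty$.
\end{Prob}

\section{Entropy function of a pair. Proof of Theorem \ref{t1}}\label{s2}

Let $\P(u,z)$ denote the Poisson extension of $u$ to $\C_+$. If $H$ is analytic in $\C_+$ and $\Re H>0$, then $|H|^{1/2}\le\sqrt2\Re H^{1/2}$. This gives Kolmogorov's inequality
\begin{equation}\label{kol}
\P(|H|^{1/2},i)\le\sqrt2\,|H(i)|^{1/2}.
\end{equation}
Let $\nu$ be a real measure with compact support in $\C\setminus\R$. Splitting $\nu$ by sign and by half-plane, we get from \eqref{kol} that
\begin{equation}\label{kol2}
\int_I\Bigl|\int\frac{d\nu(w)}{x-w}\Bigr|^{1/2}dx\le C_I\|\nu\|^{1/2}
\end{equation}
for every bounded interval $I$.

\medskip

By a \emph{pair} $f=(f_+,f_-)$ we mean two analytic functions from $\C_+$ to the open unit disk. Its reflection coefficient $\rho=\rho(f,\cdot)$ is defined in $\C_+$, and almost everywhere on $\R$, by
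$$
\rho=\frac{|f_+-\ov{f_-}|}{|1-f_+f_-|},\qquad\text{so that}\qquad 1-\rho^2=\frac{(1-|f_+|^2)(1-|f_-|^2)}{|1-f_+f_-|^2}.
$$
Let $\Sigma(f)$ be the set of real points where both $f_\pm$ have non-tangential limits in the open disk. The entropy functions of the pair are
$$
\K(f_\pm,z)=\log(1-|f_\pm(z)|^2)-\P(\log(1-|f_\pm|^2),z).
$$
They are nonnegative by Jensen's inequality. In terms of $m=i(1+f_\pm)/(1-f_\pm)$ they equal $\log\Im m(z)-\P(\log\Im m,z)$, which is the half-plane form of the entropy in \cite{Bes,BD}.

\medskip

Write $G^\sharp(z)=\ov{G(\bar z)}$. A \emph{transfer matrix} is an entire function
$$
T=\begin{pmatrix}E^\sharp&F\\F^\sharp&E\end{pmatrix},\qquad \det T=1.
$$
It satisfies $\|T(\bar z)\|=\|T(z)\|=\|T(z)^{-1}\|\ge1$. On $\R$ we have $|E|^2=1+|F|^2$, and $T$ preserves the form $|v_2|^2-|v_1|^2$. We say that $T$ \emph{takes} a pair $f$ to a pair $\tilde f$ if
$$
T\binom{f_+}{1}=A_+\binom{\tilde f_+}{1},\qquad T\binom{1}{f_-}=A_-\binom{1}{\tilde f_-}.
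$$
The multipliers $A_+=E+F^\sharp f_+$ and $A_-=E^\sharp+Ff_-$ then have no zeros in $\C_+$, and
\begin{align}
\bigl|\log|A_\pm|\bigr|&\le\log\|T\|+1&&\text{in }\C_+,\label{size}\\
A_+A_-(1-\tilde f_+\tilde f_-)&=1-f_+f_-&&\text{in }\C_+,\label{det}\\
|A_\pm|^2(1-|\tilde f_\pm|^2)&=1-|f_\pm|^2&&\text{a.e. on }\R.\label{flux}
\end{align}
As in \cite{Rem15}, it follows that $\rho(\tilde f,\cdot)=\rho(f,\cdot)$ almost everywhere on $\R$. Since $1-|\tilde f_\mp|^2\le2|1-\tilde f_+\tilde f_-|$, we also get
\begin{equation}\label{low}
1-|\tilde f_\pm|^2\ge\tfrac12\bigl(1-\rho(f,\cdot)^2\bigr)\,|1-\tilde f_+\tilde f_-|\qquad\text{a.e. on }\R.
\end{equation}

The first two lemmas describe what a transfer matrix can do to a constant pair, that is, to a pair of zero entropy.

\begin{Lem}\label{l1}
Suppose that a transfer matrix $T$ with $\log\|T(z)\|\le M(1+|z|)^{3/2}$ takes a constant pair $c$ to a pair $f$. Let $\rho_0$ be the reflection coefficient of $c$. Then
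\begin{equation}\label{sum}
\K(f_+,z)+\K(f_-,z)=\log\frac{1-\rho(f,z)^2}{1-\rho_0^2},\qquad z\in\C_+,
\end{equation}
and there is $\gamma\in\R$ such that
\begin{equation}\label{ent}
|e^{\mp i\gamma z}A_\pm(z)|^2=\frac{1-|c_\pm|^2}{1-|f_\pm(z)|^2}\,e^{\K(f_\pm,z)},\qquad z\in\C_+.
\end{equation}
\end{Lem}
\begin{proof}
The functions $A_\pm$ are entire and have no real zeros. So $f_\pm$ are continuous up to $\R$, and $|f_\pm|<1$ there. The function $1-f_+f_-$ has positive real part, hence it is outer. By \eqref{low}, the entropies are finite. The functions
$$
V_\pm(z)=\log\frac{|A_\pm(z)|^2}{1-|c_\pm|^2}+\P(\log(1-|f_\pm|^2),z)
$$
are harmonic in $\C_+$, vanish continuously on $\R$ by \eqref{flux}, and are at most $C(1+|z|)^{3/2}$.

Let $V$ be either of them. By reflection, $V(re^{i\theta})=\sum_{k\ge1}d_kr^k\sin k\theta$ for all $r$. Using $|\sin k\theta|\le k\sin\theta$ and $|V|=2\max(V,0)-V$, we obtain
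$$
|d_k|r^k\le\frac{2k}{\pi}\int_0^\pi|V(re^{i\theta})|\sin\theta\,d\theta=O(r^{3/2}),\qquad r\to\infty.
$$
Thus $V=d_1\Im z$. Since $1-f_+f_-$ is outer and $\rho(f,\cdot)=\rho_0$ on $\R$, relation \eqref{det} gives $V_++V_-=0$. Hence $V_\pm=\mp2\gamma\Im z$ for some real $\gamma$, which is \eqref{ent}. Multiplying the two identities \eqref{ent} and using \eqref{det}, we get \eqref{sum}.
\end{proof}

\begin{Lem}\label{l2}
In the setting of Lemma \ref{l1}, for all $z\in\C_+$ we have
$$
\rho(f,z)=\rho_0e^{-2|\gamma|\Im z},\qquad\Bigl|\frac{A_+'(z)}{A_+(z)}\Bigr|\le|\gamma|+\frac1{\Im z}.
$$
\end{Lem}
\begin{proof}
Put $\Psi_+=T\binom{c_+}{1}$ and $\Psi_-=T\binom{1}{c_-}$. The entropies are nonnegative, so each of them is bounded by \eqref{sum}. The Schwarz--Pick lemma gives $(1-|f_\pm(z)|^2)^{-1}\le C|z+i|^2/\Im z$. Thus \eqref{ent} yields
\begin{equation}\label{gr}
\|e^{\mp i\gamma z}\Psi_\pm(z)\|\le C(1+|z|)\,|\Im z|^{-1/2},\qquad z\in\C_+.
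\end{equation}
Let $\gamma\ge0$. The vectors $\binom{c_+}{1}$, $\binom{1}{c_-}$ form a basis, hence
$$
\|T(z)\|\le Ce^{\gamma|\Im z|}(1+|z|)\,|\Im z|^{-1/2}
$$
in $\C_+$, and by symmetry in the lower half-plane. Therefore the entire function $e^{-i\gamma z}\Psi_+$ satisfies the bound \eqref{gr} in both half-planes. The mean of its norm over $|z|=r$ is $O(r^{1/2})$, so it is constant. This means that $f_+$ is constant and $A_+=A_+(0)e^{i\gamma z}$. Moreover, $T\binom{1}{\bar c_+}=A_+^\sharp\binom{1}{\bar f_+}$. Taking the determinant of this vector and $\Psi_-$, we find
$$
A_+^\sharp A_-(f_--\bar f_+)=c_--\bar c_+.
$$
Division by \eqref{det} gives the formula for $\rho$.

If $\gamma<0$, the same argument applies to $e^{i\gamma z}\Psi_-$. It gives the formula for $\rho$ and shows that $A_-=A_-(0)e^{-i\gamma z}$. By \eqref{det}, $A_+$ is then a multiple of $e^{i\gamma z}/H$ with $H=1-f_+f_-$. Since $\Re H>0$, we have $|H'/H|\le1/\Im z$.
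\end{proof}

Theorem \ref{t1} will follow from a general statement on transfer matrices.

\begin{Prop}\label{p1}
Let transfer matrices $T_j$ take a pair $f$ to pairs $f_j$ that converge locally uniformly to a pair $f_\infty$. Assume that there are $N_j\ge1$, $N_j\to\infty$, and $r_0>0$ such that
\begin{equation}\label{hyp}
\sup_j\max_{|z|\le r}\frac{\log\|T_j(z)\|}{N_j}<\infty\ \text{ for all }r,\qquad\liminf_{j\to\infty}\max_{|z|\le r_0}\frac{\log\|T_j(z)\|}{N_j}>0.
\end{equation}
Then $f_{\infty,+}=\ov{f_{\infty,-}}$ almost everywhere on $\Sigma(f)$.
\end{Prop}

We need two more lemmas, stated under the assumptions of Proposition \ref{p1}. Fix $I=[-r,r]$, $r\ge1$, such that $\Omega=\Sigma(f)\cap I$ has positive measure. Constants below do not depend on $j$, and we often omit this index. By \eqref{size}, the harmonic functions $h_j=N_j^{-1}\log|A_{j,+}|$ are uniformly bounded on bounded subsets of $\C_+$. Passing to a subsequence, we assume that $h_j\to h$ locally uniformly.

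Let $G$ be either $E$ or $2E+F$. On $\R$ we have $1\le|E|\le|G|\le3|E|$. In particular, $\log|G/G(0)|\le CN$ for $|z|\le12r$. By Jensen's formula, $G$ has at most $CN$ zeros $z_k$ in $|z|\le6r$, and Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Tit} says that
\begin{equation}\label{lan}
\Bigl|\frac{G'(z)}{G(z)}-\sum_k\frac1{z-z_k}\Bigr|\le CN,\qquad|z|\le3r.
\end{equation}

\begin{Lem}\label{l3}
For every $\delta>0$ there is $M$ such that for each $j$ the bound
\begin{equation}\label{nor}
\log\|T_j(x+\zeta/N_j)\|\le M(1+|\zeta|)^{3/2},\qquad\zeta\in\C,\quad|\zeta|\le N_j,
\end{equation}
holds for all $x\in\Omega$ outside a set of measure at most $\delta$.
\end{Lem}
\begin{proof}
We begin with $\zeta=0$; for shifts, a bound of this kind is due to Y.~Last and B.~Simon \cite{LS}. On $\Omega$ we have $\|T\|\le2|E|\le2|A_+|/(1-|f_+|)$. By \eqref{flux} and \eqref{low},
$$
\|T_j(x)\|^2\le\frac{c(x)}{|1-f_{j,+}(x)f_{j,-}(x)|}\qquad\text{for a.e. }x\in\Omega,
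$$
with a finite function $c$ independent of $j$. The functions $1/(1-f_{j,+}f_{j,-})$ have positive real part, and their values at $i$ converge. By \eqref{kol}, $\|T_j\|$ is bounded uniformly in $j$ outside a subset of $\Omega$ of measure $\delta/2$.

To leave the real line we use an argument of Boole--Cartan type. Let $\Lambda\ge1$. By \eqref{kol2} and the weak type bound for the maximal function of $\sum_k\delta_{\Re z_k}$, all $x\in I$ outside a set of measure $C\Lambda^{-1/2}$ satisfy
$$
\Bigl|\sum_k\frac1{x-z_k}\Bigr|\le\Lambda N,\qquad\#\{k:|x-z_k|\le s\}\le\Lambda Ns\quad\text{for all }s>0.
$$
For such $x$, the $k$-th nearest zero is at distance at least $k/(\Lambda N)$. From \eqref{lan} and the inequality $\log|1+w|\le\Re w+2|w|^{3/2}$ we get
$$
\log\Bigl|\frac{G(x+\zeta/N)}{G(x)}\Bigr|\le(C+\Lambda)|\zeta|+2(\Lambda|\zeta|)^{3/2}\sum_{k\ge1}k^{-3/2}.
$$
The entries of $T$ are linear combinations of $G$ and $G^\sharp$ for our two choices of $G$. It remains to take $\Lambda$ large.
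\end{proof}

The next lemma replaces monotonicity. Put $g_j=A_{j,+}'/(N_jA_{j,+})$. This function is analytic in $\C_+$, and $|g_j|=|\nabla h_j|$.

\begin{Lem}\label{l4}
There is $C$ such that for all $L\ge1$ and $\eps\in(0,1)$,
$$
\limsup_{j\to\infty}\bigl|\{x\in I:\ |g_j(x+iL/N_j)|<\eps\}\bigr|\le\frac{C}{\log(1/\eps)}.
$$
\end{Lem}
\begin{proof}
Let $D=\{z\in\C_+:|z|<3r/2\}$, and let $\omega_z$ be the harmonic measure of $D$. We first check that $h$ is not constant. For fixed $z\in\C_+$, the product $A_+A_-$ is bounded in $j$ by \eqref{det}, so
$$
\|T_j(z)\|\le C_z\max_\pm|A_{j,\pm}(z)|\le C_z'e^{N_j|h_j(z)|}.
$$
If $h\equiv0$, then the nonnegative, locally bounded subharmonic functions $N_j^{-1}\log\|T_j\|$ tend to zero off $\R$. By the area mean value inequality they tend to zero locally uniformly in $\C$, which contradicts \eqref{hyp}. On the other hand, $h_j\to0$ in measure on $\Omega$ by \eqref{size} and Lemma \ref{l3}. Hence $|h(z)|\le C(1-\omega_z(\Omega))$ in $D$, and $h$ is not a nonzero constant either. Fix $z_0\in D$ with $\nabla h(z_0)\ne0$.

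Next we bound $g_j$ from above. Put $I'=[-3r,3r]$. In a thin rectangle around $I'$, depending on $j$, we have $|F^\sharp|<|E|$. In its upper half $\Re(A_+/E)>0$. So we can choose branches such that $|\arg E(0)|\le\pi$ and $|\arg A_+-\arg E|\le\pi/2$ there. Let $\alpha$ and $\beta$ be the boundary values of $\arg A_+$ and $\arg E$ on $I'$. By \eqref{lan}, the variation of $\beta$ is at most $CN$, since each zero contributes at most $\pi$. Hence $|\alpha|,|\beta|\le CN$. Write
$$
\log A_+=\Phi+W,\qquad\Phi(z)=\frac1\pi\int_{I'}\frac{\alpha(s)\,ds}{s-z}.
$$
The function $\Im W$ is bounded near $I'$ and has zero boundary values almost everywhere on it. So $W$ extends by reflection to the disk $|z|<3r$. The area integral of $|\Re W|$ over this disk is $O(N)$, by \eqref{size} and because $\|\Phi\|_{H^2}\le CN$. Therefore $|W'|\le CN$ for $|z|\le2r$. For such $z\in\C_+$, integration by parts gives
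$$
\Phi'(z)=\frac1\pi\int_{I'}\frac{d\beta(s)}{s-z}+O(N)+O(1/\Im z).
$$
Now \eqref{kol2} implies
$$
\int_{-3r/2}^{3r/2}|g_j(x+iy)|^{1/2}dx\le C,\qquad1/N_j\le y\le r/2.
$$
Also, $|g_j(z)|\le C/\Im z$ for $|z|\le2r$, because $h_j$ is bounded.

Set $\tilde g_j=g_j(\cdot+iL/N_j)$. The measure $\omega_{z_0}$ has bounded density with respect to arc length. The last two bounds thus give $\int\log^+|\tilde g_j|\,d\omega_{z_0}\le C$ for large $j$, with $C$ independent of $L$. Since $\log|\tilde g_j|$ is subharmonic and $|\tilde g_j(z_0)|\to|\nabla h(z_0)|$, we obtain
$$
\limsup_{j\to\infty}\int\log^+\frac1{|\tilde g_j|}\,d\omega_{z_0}\le C-\log|\nabla h(z_0)|.
$$
The density of $\omega_{z_0}$ is bounded below on $I$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Fix $\delta>0$, $L\ge2$, and $\eps=L^{-1/2}$. Let $\Omega_j$ be the set of $x\in\Omega$ for which \eqref{nor} holds and $|g_j(x+iL/N_j)|\ge\eps$. We claim that
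\begin{equation}\label{pt}
\limsup_{j\to\infty}\mathbf 1_{\Omega_j}(x)\,\rho(f_j,x+iL/N_j)\le e^{2-2\eps L},\qquad x\in\Omega.
\end{equation}
Take any subsequence along which $x\in\Omega_j$. By Montel's theorem, along a further subsequence $T_j(x+\zeta/N_j)$ converges locally uniformly to a transfer matrix $T(\zeta)$ with $\log\|T(\zeta)\|\le M(1+|\zeta|)^{3/2}$. The pairs $f(x+\zeta/N_j)$ converge in $\C_+$ to the constant pair $c=f(x)$.

The vector $T\binom{c_+}{1}=\binom{B}{A}$ does not vanish. It satisfies $|B|\le|A|$ in $\C_+$ and $|B|<|A|$ on $\R$. By the maximum principle, $|B/A|<1$ in $\C_+$. The same reasoning applies to $T\binom1{c_-}$. Thus $T$ takes $c$ to a pair, and this pair and its multipliers are the limits of $f_j$ and $A_{j,\pm}$ at $x+\zeta/N_j$. Lemma \ref{l2} at the point $iL$ shows first that $|\gamma|\ge\eps-1/L$, and then that the reflection coefficient is at most $e^{2-2\eps L}$. This proves \eqref{pt}.

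Integrate \eqref{pt} by Fatou's lemma, estimate $|\Omega\setminus\Omega_j|$ by Lemmas \ref{l3} and \ref{l4}, and let $\delta\to0$. We get
\begin{equation}\label{fin}
\limsup_{j\to\infty}\int_\Omega\rho(f_j,x+iL/N_j)\,dx\le\frac C{\log L}.
\end{equation}
The harmonic functions $d_j=f_{j,+}-\ov{f_{j,-}}$ satisfy $|d_j|\le2\rho(f_j,\cdot)\le2$. The shifted functions $d_j(\cdot+iL/N_j)$ converge to $d_\infty$ in $\C_+$, so their boundary values converge weak-$*$ in $L^\infty(\R)$. By \eqref{fin}, $\int_\Omega|d_\infty|\,dx\le2C/\log L$. Now let $L\to\infty$, and then $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Associate with a Jacobi matrix the pair $f_\pm=(m_\pm-i)/(m_\pm+i)$. Then $\Sigma(f)=\Sigma(J)$ up to a null set, and $m_+=-\ov{m_-}$ means $f_+=\ov{f_-}$. For a solution of $J\psi=z\psi$ put
$$
\Psi_n=\begin{pmatrix}1&-i\\1&i\end{pmatrix}\binom{-\psi_{n+1}}{a_n\psi_n}.
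$$
For the Weyl solutions, $\Psi_0$ is a multiple of $\binom{f_+}1$ or $\binom1{f_-}$. Conjugation by the constant matrix above turns entire matrices of determinant one that are real on $\R$ into transfer matrices. In particular, $\Psi_0\mapsto\Psi_n$ is a transfer matrix, so the values of $\rho$ on $\R$ are invariant under shifts.

\smallskip

\emph{Lower bound for $a_n$.} We have $m_-=-1/(a_0^2\tilde m)$, where $m_+$ and $\tilde m$ are the Stieltjes transforms of the spectral probability measures of $J$ restricted to $n\ge1$ and to $n\le0$. Considering separately the cases $a_0^2|m_+\tilde m|\le1/2$ and $a_0^2|m_+\tilde m|>1/2$, we see that
$$
1-\rho^2=\frac{4a_0^2\Im m_+\Im\tilde m}{|1-a_0^2m_+\tilde m|^2}\le16a_0^2|m_+\tilde m|.
$$
By the Cauchy--Schwarz inequality, \eqref{kol}, and shift invariance,
\begin{equation}\label{an}
\inf_na_n\ge a_*:=\tfrac18\,\P\bigl((1-\rho^2)^{1/4},i\bigr)^2>0.
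\end{equation}

\emph{The transfer matrix of a flow.} Let $J(t)=(tp)\cdot J$. Constants below may depend on $J$ and $\deg p$. By \eqref{an}, for $|z|\le r$ the solutions of $J\psi=z\psi$ satisfy $|\psi_n|\le Ce^{K|n|}\|\Psi_0\|$ with $K=K(r)$. The band matrices $P(t)$ have entries $O(\|p\|)$. So the equation $\dot\psi=P(t)\psi$ is uniquely solvable in the space with norm $\|e^{-(K+1)|n|}\psi_n\|_{\ell^2}$, and the norm grows at most by the factor $e^{C\|p\||t|}$. The sequence $(J(t)-z)\psi(t)$ solves the same equation and vanishes at $t=0$. Hence $J(t)\psi(t)=z\psi(t)$. Using the weight on one half-line only, we see that Weyl solutions evolve into Weyl solutions.

The Wronskian of two solutions is $\chi^\top[\Pi,J]\psi$, where $\Pi$ is the projection onto the sites $n\ge1$. By the Jacobi identity, its time derivative is $\chi^\top[[\Pi,P],J]\psi$. This is zero, because $[\Pi,P]$ has finitely many nonzero entries. It follows that $T:\Psi_0(0)\mapsto\Psi_n(1)$ is a transfer matrix. It takes the pair of $J$ to the pair of $S^n(p\cdot J)$, and
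\begin{equation}\label{up}
\max_{|z|\le r}\log\|T(z)\|\le C_r(1+\|p\|+|n|).
\end{equation}
Consequently, \eqref{an} holds with the same $a_*$ for all matrices $S^n(p\cdot J)$ and for $J_\infty$.

\smallskip

\emph{Lower bound for $T$.} Let $|z|>\|J\|$, and normalize $\psi^+_0(0)=1$. The functions $z\psi^+_{k+1}/\psi^+_k$ are analytic and nonzero in this region, including $z=\infty$. From the definition of $P$,
$$
\frac{\dot\psi_0^+}{\psi_0^+}=-p(z)+p(J)_{00}+2\sum_{k\ge1}p(J)_{0k}\frac{\psi^+_k}{\psi^+_0}.
$$
So $\varphi(z)=\log|\psi_n^+(1)|$ differs from $-\Re p(z)-n\log|z|$ by a function harmonic for $\|J\|<|z|\le\infty$. Thus $2\partial_z\varphi=-p'(z)-n/z+O(z^{-2})$. Cauchy's formula for the Laurent coefficients and the gradient estimate for harmonic functions give
$$
\|p\|+|n|\le C\max\{|\varphi(z)|:\ 2\|J\|\le|z|\le3\|J\|\}.
$$
On this annulus $\|\Psi^+_n\|$ is comparable to $|\psi_n^+|$ by \eqref{an}, hence $|\varphi|\le\log\|T\|+C$.

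We have verified \eqref{hyp} with $N_j=1+\|p_j\|+|n_j|$. Bounded entrywise convergence implies strong resolvent convergence of the half-line restrictions. So the pairs of $S^{n_j}(p_j\cdot J)$ converge to the pair of $J_\infty$, and Proposition \ref{p1} applies.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s3}

From now on $J(t)$ solves \eqref{toda}, and $J_0$ is the free matrix, $a_n\equiv1$, $b_n\equiv0$. Any limit of matrices $S^nJ(t)$ is a strong limit, so its spectrum lies in $\sigma(J)$. An isolated point $\lambda$ of $\sigma(J)$ is a simple eigenvalue. Let $e(t)$ be the corresponding real unit eigenvector of $J(t)$, chosen so that $\dot e=Pe$, and let $n_\lambda(t)$ be a site where $|e_n(t)|$ is maximal. The first lemma holds for every bounded $J$.

\begin{Lem}\label{l5}
We have $\inf_t|e_{n_\lambda(t)}(t)|>0$. If $S^{n_j}J(t_j)\to J_\infty$, then $\lambda\in\sigma(J_\infty)$ if and only if $n_j-n_\lambda(t_j)$ is bounded. Otherwise $|n_j-n_\lambda(t_j)|\to\infty$.
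\end{Lem}
\begin{proof}
On a small circle around $\lambda$, the Combes--Thomas estimate bounds the entries of $(J(t)-z)^{-1}$ by $Ce^{-c|n-m|}$, uniformly in $t$. Integration over the circle gives the same bound for $|e_n(t)e_m(t)|$. Hence $e_n(t)^2\le Ce^{-c|n-n_\lambda(t)|}$. Since $\|e(t)\|=1$, the first claim follows.

The spectral projections of $S^{n_j}J(t_j)$ at $\lambda$ converge strongly to that of $J_\infty$. The limit is nonzero if $n_j-n_\lambda(t_j)$ has a bounded subsequence, and it is zero if this sequence is unbounded.
\end{proof}

In the next two lemmas $J$ is as in Theorem \ref{t2}. Let $\HH$ be the closure of $\{S^nJ(t):n\in\Z,\ t\in\R\}$. This set is compact and shift invariant. Each $J'\in\HH$ has only isolated simple eigenvalues outside $[-2,2]$. By Theorem \ref{t1} and the invariance of $\rho$, we also have $\Sigma(J')=[-2,2]$ up to a null set.

The Denisov--Rakhmanov theorem \cite{Den} says that a half-line Jacobi matrix with essential spectrum $[-2,2]$ and almost everywhere positive spectral density on $[-2,2]$ has $a_n\to1$, $b_n\to0$. Thus $S^nJ'\to J_0$ as $n\to\pm\infty$ for every $J'\in\HH$. So the point mass at $J_0$ is the only shift invariant probability measure on $\HH$. By unique ergodicity, for every continuous function $\phi$ on $\HH$,
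\begin{equation}\label{erg}
\frac1\ell\sum_{k=0}^{\ell-1}\phi(S^kJ')\to\phi(J_0),\qquad\ell\to\infty,\quad\text{uniformly in }J'\in\HH.
\end{equation}

\begin{Lem}\label{l6}
For every eigenvalue $\lambda\notin[-2,2]$ we have $n_\lambda(t)/t\to v_\lambda$ as $t\to+\infty$.
\end{Lem}
\begin{proof}
Write $z=w+w^{-1}$ with $|w|<1$, and put
$$
\Theta(t,n,z)=n\log|w|+t\Re(w-w^{-1}).
$$
This function is harmonic in $z\notin[-2,2]$. Fix a nonreal $z$ and let the Weyl solutions evolve by $\dot\psi=P\psi$. The quantities $\log|\psi^\pm_{n+1}/\psi^\pm_n|$ and $\partial_t\log|\psi_n^\pm|$ are continuous functions of $S^nJ(t)\in\HH$. At $J_0$ they equal $\pm\log|w|$ and $\pm\Re(w-w^{-1})$. Also, $\log|\psi_0^\pm(t)|$ differs by $O(\ell)$ from the average of $\log|\psi_k^\pm(t)|$ over $0\le k<\ell$. Apply \eqref{erg} to the time derivative of this average, and then to the increments in $n$. We get
\begin{equation}\label{lyap}
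\log|\psi_n^\pm(t)|=\pm\Theta(t,n,z)+o(|t|+|n|).
\end{equation}

Near $\lambda$ the half-line resolvents are meromorphic. So we can take $\psi^\pm(0)$ analytic in $z$ and nonzero there. At $z=\lambda$ both are multiples of $e(0)$. Let $t_j\to+\infty$, $n_j=n_\lambda(t_j)$, $N_j=t_j+|n_j|$, and assume that $(t_j,n_j)/N_j\to(\tau,\nu)$. The subharmonic functions $N_j^{-1}\log|\psi^\pm_{n_j}(t_j)|$ are uniformly bounded above near $\lambda$ by \eqref{up}. They tend to zero at $\lambda$ by Lemma \ref{l5}, and to $\pm\Theta(\tau,\nu,z)$ at nonreal points by \eqref{lyap}. The mean value inequality and Fatou's lemma give $0\le\pm\Theta(\tau,\nu,\lambda)$. Hence $\Theta(\tau,\nu,\lambda)=0$, that is, $\nu=v_\lambda\tau$. As $\tau+|\nu|=1$, the lemma follows.
\end{proof}

\begin{Lem}\label{l7}
Let $J'\in\HH$ be reflectionless on $[-2,2]$. If $\sigma(J')=[-2,2]$, then $J'=J_0$. If $\sigma(J')=[-2,2]\cup\{\lambda\}$ with $|\lambda|>2$, then the coefficients of $J'$ satisfy $(a_n-1,b_n)=s_\lambda(n-x)$ for some $x\in\R$.
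\end{Lem}
\begin{proof}
This fact is standard, and we only reduce it to the short range case. The diagonal resolvent entry $R_n(z)$ of $J'$ equals $-1/(a_n^2(m_++m_-))$, with the Weyl functions of $S^nJ'$. So its argument is $\pi/2$ almost everywhere on $[-2,2]$. The exponential representation of Herglotz functions gives
$$
R_n(z)=-\frac1{\sqrt{z^2-4}}\Bigl(1+\frac{c_n}{z-\lambda}\Bigr).
$$
Here $c_n=0$ in the first case. In the second case $c_n$ is proportional to the square of the eigenvector, so it decays exponentially. Expanding at infinity, we find
$$
b_n=c_n,\qquad a_n^2+a_{n-1}^2=2+\lambda c_n-c_n^2.
$$
Since $a_n\to1$ as $n\to\pm\infty$, in the first case $J'=J_0$. In the second case $J'-J_0$ decays exponentially, and $J'$ has zero reflection coefficient and one eigenvalue. Short range matrices are determined by their reflection coefficient, eigenvalues and norming constants \cite[Chapter 10]{Tes}, and such data correspond to the one-soliton matrices.
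\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The velocities $v_{\lambda_k}$ are distinct. By Lemmas \ref{l5} and \ref{l6}, a limit of $S^{n_j}J(t_j)$ with $t_j\to+\infty$ has at most one eigenvalue outside $[-2,2]$. By Theorem \ref{t1} and Lemma \ref{l7}, it is either $J_0$ or a single soliton.

In particular, the limit points of $S^{n_{\lambda_k}(t)}J(t)$ have the form $s_{\lambda_k}(\cdot-x)$. They form a compact set not containing $J_0$, so $x$ is bounded on this set. We can therefore choose $x_k(t)=n_{\lambda_k}(t)+O(1)$ such that, for every $\ell$,
\begin{equation}\label{loc}
\max_{|n-x_k(t)|\le\ell}|u_n(t)-s_{\lambda_k}(n-x_k(t))|\to0,\qquad t\to+\infty.
\end{equation}
By Lemma \ref{l6}, $x_k(t)/t\to v_{\lambda_k}$.

Fix $K$ and let $\mathcal R_n(t)$ be the remainder in \eqref{res}. Choose $t_j\to+\infty$ and $n_j$ such that $|\mathcal R_{n_j}(t_j)|$ tends to $\limsup_t\|\mathcal R(t)\|_{\ell^\infty}$ and $S^{n_j}J(t_j)$ converges. If the limit is $J_0$, then $|n_j-x_k(t_j)|\to\infty$ for all $k$, and $\mathcal R_{n_j}(t_j)\to0$. Otherwise $n_j-x_k(t_j)$ is bounded for exactly one $k$. If $k\le K$, then $\mathcal R_{n_j}(t_j)\to0$ by \eqref{loc}. If $k>K$, the limit of $|\mathcal R_{n_j}(t_j)|$ is at most $\|s_{\lambda_k}\|_\infty$. So
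$$
\limsup_{t\to+\infty}\|\mathcal R(t)\|_{\ell^\infty}\le\sup_{k>K}\|s_{\lambda_k}\|_\infty,
$$
where an empty supremum is zero. The eigenvalues can accumulate only at $\pm2$, and \eqref{res} follows.

Now let the energy be finite. Then $J-J_0$ is Hilbert--Schmidt, so $\sigma_{\rm ess}(J)=[-2,2]$. By the theorem of R.~Killip and B.~Simon \cite[Theorem 1]{KS}, the spectral density $\mu'$ of each half-line restriction satisfies $\int_{-2}^2\sqrt{4-x^2}\,\log\mu'(x)\,dx>-\infty$. Hence $\Sigma(J)=[-2,2]$ up to a null set. Conservation of energy gives $\|u(t)\|_{\ell^2}\le M$ for all $t$. The solitons separate, so by \eqref{loc} the sum of the first $K$ of them has $\ell^2$ norm at most $M+o(1)$. Thus $\limsup_t\|\mathcal R(t)\|_{\ell^2}\le2M$ for every $K$. Interpolation between $\ell^2$ and $\ell^\infty$ completes the proof.
\end{proof}

Away from the solitons, the same argument works over any background.

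\begin{Prop}\label{p2}
Let $J$ be bounded, and suppose that $\mathfrak e=\sigma_{\rm ess}(J)$ has positive measure and equals $\Sigma(J)$ up to a null set. Let $t_j\to\infty$, and let $|n_j-n_\lambda(t_j)|\to\infty$ for every eigenvalue $\lambda\notin\mathfrak e$. Then each limit point of $S^{n_j}J(t_j)$ has spectrum in $\mathfrak e$ and is reflectionless on $\mathfrak e$.
\end{Prop}
\begin{proof}
Combine Theorem \ref{t1} and Lemma \ref{l5}.
\end{proof}

When $\mathfrak e$ is a finite union of intervals, the conclusion means convergence to the isospectral torus. By \cite{DKS}, the assumptions on $J$ hold for all $\ell^2$ perturbations of a periodic matrix with all gaps open. Short range perturbations were studied in \cite{KaT}.

\medskip

Finally, Proposition \ref{p1} is not tied to Jacobi matrices. The KdV equation $q_t=6qq_x-q_{xxx}$, with real $q$, is the compatibility condition of
\begin{equation}\label{kdv}
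-\psi_{xx}+q\psi=z\psi,\qquad\psi_t=(4z+2q)\psi_x-q_x\psi.
\end{equation}
We form a pair from $m_\pm=\pm\psi^\pm_x/\psi^\pm$ at $x=0$ as before. The defocusing NLS equation $iq_t+q_{xx}=2|q|^2q$ is the compatibility condition of
\begin{equation}\label{nls}
\psi_x=(-iz\sigma_3+Q)\psi,\qquad\psi_t=\bigl(-2iz^2\sigma_3+2zQ+i\sigma_3(Q_x-Q^2)\bigr)\psi,
\end{equation}
where $\sigma_3=\operatorname{diag}(1,-1)$ and $Q=\left(\begin{smallmatrix}0&q\\\bar q&0\end{smallmatrix}\right)$. Here the pair is $f_+=\psi_1^+/\psi_2^+$, $f_-=\psi_2^-/\psi_1^-$ at $x=0$.

\begin{Prop}\label{p3}
Let $q$ be a smooth solution of either equation, with $q$, $q_x$, $q_{xx}$ bounded on $[0,\infty)\times\R$, and let $f$ be the pair of $q(0,\cdot)$. If $t_j+|x_j|\to\infty$ and $q(t_j,\cdot+x_j)\to q_\infty$ locally uniformly, then $q_\infty$ is reflectionless on $\Sigma(f)$.
\end{Prop}
\begin{proof}
Write \eqref{kdv} as a system for $(\psi_x-i\psi,\psi_x+i\psi)$. In both cases the coefficient matrices are traceless and bounded in $(t,x)$, locally uniformly in $z$. The propagator $T$ from $(0,0)$ to $(t,x)$ is a transfer matrix, and $\log\|T\|\le C_r(t+|x|)$ for $|z|\le r$. For fixed $t$, the propagator in time is bounded uniformly in $x$, so Weyl solutions evolve into Weyl solutions. The pairs converge because the potentials are uniformly bounded and converge locally.

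It remains to check the lower bound in \eqref{hyp} for $N_j=1+t_j+|x_j|$. Let $\varphi(z)$ be the increment from $(0,0)$ to $(t,x)$ of $\log|\psi^+|$ for KdV, and of $\log|\psi_2^+|$ for NLS. Let $k$ be large. For KdV we have $m_+(-k^2)=-k+O(1/k)$ uniformly in $(t,x)$, so \eqref{kdv} gives
$$
\varphi(-k^2)=-kx+4k^3t+O(|x|/k+kt).
$$
For NLS we have $|f_+|<1$, so \eqref{nls} gives
$$
\varphi(ik\pm k)=-kx\mp4k^2t+O(|x|+kt).
$$
Fix $k$ large enough. Then $|\varphi|\ge t+|x|$ at one of the points $-k^2$, $-4k^2$ in the first case, and at one of the points $ik\pm k$ in the second. At these points $|\varphi|\le\log\|T\|+C$, and Proposition \ref{p1} applies.
\end{proof}

\end{document}
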